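\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\IO}{\mathrm{IO}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\G}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\hs}{\mathfrak{h}}

\begin{document}

\title[Superrigidity for the Torelli subgroup of $\Aut(F_N)$]{$ME$ and $OE$ Superrigidity for the Torelli Subgroup of $\Aut(F_N)$ and the Andreadakis--Johnson Filtration}
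\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\geq 3$ and let $\IA_N$ be the group of automorphisms of the free group $F_N$ that act trivially on homology. We prove that every countable group measure equivalent to $\IA_N$ is virtually isomorphic to it, and that all free, ergodic, probability measure preserving actions of $\IA_N$ are stably $OE$-superrigid. The same holds for a large class of subgroups of $\IA_N$, which includes every term of the Andreadakis--Johnson filtration. We also determine the lattice embeddings of these groups and classify them up to measure equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Rigidity in orbit equivalence goes back to Zimmer's work on higher rank lattices \cite{Zi80}. Two free, ergodic, probability measure preserving (p.m.p.) actions of countable groups are \emph{stably orbit equivalent} if their orbit relations become isomorphic after restriction to non-null subsets. They are \emph{stably conjugate} if they are conjugate up to induction from finite index subgroups and division by finite normal subgroups. An action is \emph{stably $OE$-superrigid} if every action stably orbit equivalent to it is stably conjugate to it. Furman found the first such actions \cite{Fu99a,Fu99b}. Kida then proved that every free, ergodic, p.m.p.\ action of the mapping class group of a non-exceptional surface has this property \cite{Ki08,Ki10}.

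Kida's theorem has been extended in two directions. Chifan and Kida \cite{CK15} passed to normal subgroups of infinite index, among them the Torelli group and the Johnson kernel of a surface. Guirardel and Horbez \cite{GH21} passed from surfaces to free groups and treated $\Out(F_N)$ for $N\geq 3$. See also \cite{HH21} for handlebody groups. These works leave open the problem that combines the two directions, namely the rigidity of the \emph{Torelli subgroup}
\[\IA_N=\ker\big(\Aut(F_N)\to GL_N(\mathbb Z)\big)\]
and of the terms of the \emph{Andreadakis--Johnson filtration} \cite{An65},
\[\mathcal A_N(c)=\ker\big(\Aut(F_N)\to \Aut(F_N/\gamma_{c+1}F_N)\big),\qquad c\geq 1.\]
Here $\gamma_cF_N$ is the lower central series, so that $\mathcal A_N(1)=\IA_N$. The closest results in the literature are algebraic. Bridson and Wade proved that the abstract commensurator of $\IA_N$ is $\Aut(F_N)$ \cite{BW24}, and Horbez and Wade computed the commensurators of the analogous subgroups of $\Out(F_N)$ \cite{HW20}.

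We solve this problem for all $N\geq 3$. Call a subgroup $\G<\IA_N$ \emph{rich} if there is a non-trivial word $u(a,b)\in F_2$ such that, for every basis $x_1,\ldots,x_N$ of $F_N$, the group $\G$ contains the automorphism
\begin{equation}\label{eq-rich}
x_N\mapsto x_N\,u(x_1,x_2),\qquad x_i\mapsto x_i\quad (i<N).
\end{equation}
For a normal subgroup of $\Aut(F_N)$ it is enough to check one basis. Taking $u\in\gamma_{c+1}F_2$ shows that $\mathcal A_N(c)$ is rich. The automorphisms \eqref{eq-rich} with $u\in[F_2,F_2]$ form a non-abelian free subgroup of $\IA_N$, so all terms of the lower central series and of the derived series of $\IA_N$ are rich as well. So is the kernel of the Magnus representation, which is the kernel of the action on $F_N/F_N''$.

\begin{main}\label{main1}
Let $N\geq 3$ and let $\G$ be $\IA_N$, a term of the Andreadakis--Johnson filtration, or any other rich subgroup of $\IA_N$. Then every free, ergodic, p.m.p.\ action of $\G$ is stably $OE$-superrigid.
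\end{main}

Two countable groups are \emph{measure equivalent} ($ME$) in the sense of Gromov exactly when they have stably orbit equivalent actions \cite{Fu99b}. They are \emph{virtually isomorphic} if they are isomorphic up to finite index subgroups and finite kernels. Our proof also gives the following.

\begin{main}\label{main2}
Let $N\geq 3$ and let $\G$ be a rich subgroup of $\IA_N$.
\begin{enumerate}
\item[(i)] Every countable group measure equivalent to $\G$ is virtually isomorphic to $\G$.
\item[(ii)] If $\G$ is a lattice in a locally compact, second countable group $H$, then $H$ has an open subgroup of finite index of the form $\G\ltimes K$ with $K$ compact.
\end{enumerate}
\end{main}

\begin{mcor}\label{main3}
Let $N_1,N_2\geq 3$. Rich subgroups $\G_1<\IA_{N_1}$ and $\G_2<\IA_{N_2}$ are measure equivalent if and only if $N_1=N_2$ and some $\Aut(F_{N_1})$-conjugate of $\G_1$ is commensurable with $\G_2$. In particular, no two of the groups $\mathcal A_N(c)$ with $N\geq 3$ and $c\geq 1$ are measure equivalent.
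\end{mcor}

The bound on $N$ is sharp, since $\IA_2$ is free. We do not treat the image of $\IA_N$ in $\Out(F_N)$, because our arguments use the action on the boundary of $F_N$.

\subsection{Comments on the proofs}
The plan is that of Chifan and Kida \cite{CK15}, which builds on \cite{Ki10}. One chooses a complex whose vertices are visible inside the given normal subgroup, and recognizes the subgroupoids attached to vertices through the subgroupoids that normalize them. A self-coupling then gives a measurable family of automorphisms of the complex. Combinatorial rigidity turns this into tautness, and Furman's machinery finishes the proof.

For surfaces, the recognition step rests on canonical reduction systems. We replace these by two statements about commuting subgroups. Proposition \ref{prop-fix} shows, roughly, that a subgroup commuting with a non-amenable group of inner automorphisms still fixes a non-trivial element of $F_N$ on the other side of a coupling. Its proof combines a compactness argument on triples of boundary points with Adams' boundary method \cite{Ad94} and a convexity argument familiar from Popa's intertwining theorem \cite{Po06}. Proposition \ref{prop-dim} shows that a coupling has to send certain subgroups to inner automorphisms. It uses the dimension of the Torelli subgroup of $\Out(F_N)$ \cite{BBM07} and top-dimensional $\ell^2$-cycles, in the spirit of \cite{Ga02,GN21}. The idea of locating inner automorphisms by means of products of $2N-3$ free groups is due, at the level of groups, to Bridson and Wade \cite{BW24}.

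Bridson and Wade point out that the deeper terms of the filtration give no evident access to free factors of rank one. We therefore work with free factors of corank one only, and prove the required combinatorial rigidity directly (Proposition \ref{prop-forest}). The results of \cite{GH21} and \cite{BW24} are not used.

\subsection{Organization of the paper}
Section \ref{sec-pre} collects facts about free groups. Section \ref{sec-groupoid} sets up the groupoids and proves the two statements on commuting subgroups. Tautness is proved in Section \ref{sec-taut}, and the results above are deduced in Section \ref{sec-appl}.

\section{Preliminaries on automorphisms of free groups}\label{sec-pre}

\subsection{Fixed subgroups and splittings}
Throughout, $N\geq 3$, $F=F_N$ and $k=2N-4$. We identify $F$ with the group of inner automorphisms, so that $\varphi w\varphi^{-1}=\varphi(w)$ for $\varphi\in\Aut(F)$ and $w\in F$. For $P\subset F$, let $C(P)$ and $\Stab(P)$ be its pointwise and setwise stabilizers in $\Aut(F)$. For $H<\Aut(F)$, let $\Fix(H)<F$ be the subgroup of elements fixed by $H$. A subgroup $P<F$ is \emph{root-closed} if $w^n\in P$ with $n\neq 0$ implies $w\in P$.

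\begin{lem}\label{lem-free}
\begin{enumerate}
\item[(i)] For every $H<\Aut(F)$, the group $\Fix(H)$ is root-closed and has rank at most $N$. Every ascending chain of subgroups of $F$ of rank at most $N$ stabilizes.
\item[(ii)] Let $P<F$ be non-trivial, finitely generated and root-closed. Then $F\cap\Stab(P)=P$. If $P$ contains a non-trivial normal subgroup of a finitely generated group $A<F$, then $A<P$.
\item[(iii)] An element of $\IA_N$ that preserves a finite subset of $F$ fixes it pointwise. Hence $\Fix(\varphi^n)=\Fix(\varphi)$ for $\varphi\in\IA_N$ and $n\neq 0$, and $\IA_N$ is torsion-free.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), root-closedness follows from uniqueness of roots. The rank bound is due to Dicks and Ventura \cite{DV96}, and the chain condition to Takahasi \cite{Ta51}.

A finitely generated subgroup of a free group that contains a non-trivial normal subgroup has finite index \cite[Section I.3]{LS77}. For (ii), apply this to $P$ in its normalizer, and to $P\cap A<A$, which is finitely generated by Howson's theorem.

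For (iii), choose orders on the free abelian groups $\gamma_cF/\gamma_{c+1}F$ and order $F$ lexicographically. The group $\IA_N$ acts trivially on these quotients, so it preserves this total order.
\end{proof}

The group $\Aut(F)$ acts by homeomorphisms on the boundary $\partial F$. The subgroup $F$ acts properly on the space of triples of distinct points. The action on $\partial F$ of any subgroup $F'<F$ is amenable: there are Borel maps $m_n\colon\partial F\to\Prob(F')$ with $\|m_n(w\xi)-wm_n(\xi)\|_1\to 0$ for all $w\in F'$ and $\xi\in\partial F$ \cite{AR00}.

\begin{theorem}[\cite{BBM07}]\label{thm-bbm}
The group $\IO_N=\IA_N/F$ has an Eilenberg--MacLane space of dimension $k=2N-4$.
\end{theorem}

In particular $\IO_N$ is torsion-free, and it acts freely on a countable contractible simplicial complex $E$ of dimension $k$.

We also need the canonical JSJ tree of Guirardel and Levitt. In assertion (ii) below, a non-abelian member of $\mathcal H$ lies neither in a cyclic nor in a quadratically hanging vertex group, so the vertex in question is rigid.

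\begin{theorem}[{\cite[Section 3 and Proposition 4.7]{GL15}}]\label{thm-jsj}
Let $\mathcal H$ be a finite family of finitely generated subgroups of $F$, and assume that there is no non-trivial free splitting of $F$ in which all of them are elliptic. Let $J$ be a group of automorphisms, each of which acts on each member of $\mathcal H$ as a conjugation by an element of $F$. Then $F$ acts on a tree $T$, possibly a point, with infinite cyclic edge stabilizers and with the members of $\mathcal H$ elliptic, such that:
\begin{enumerate}
\item[(i)] every $\varphi\in J$ is realized by a $\varphi$-equivariant automorphism of $T$;
\item[(ii)] if a vertex $v$ is fixed by a non-abelian member of $\mathcal H$, then a finite index subgroup of $J$ acts on the stabilizer $G_v$ by conjugations by elements of $F$.
\end{enumerate}
\end{theorem}

\subsection{Transvections}
Given a decomposition $F=B\ast\langle t\rangle$ and $w\in B$, define $r_w,l_w\in C(B)$ by $r_w(t)=tw$ and $l_w(t)=w^{-1}t$. The maps $w\mapsto r_w$ and $w\mapsto l_w$ are injective homomorphisms with commuting images. Replacing $t$ by $t^{-1}$ exchanges them. Since $tr_wt^{-1}=t\,r_w(t)^{-1}r_w$, we have
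\begin{equation}\label{eq-diag}
r_w=(twt^{-1})\,(tr_wt^{-1}),\qquad\text{where } tr_wt^{-1}\in C(tBt^{-1}).
\end{equation}

Let $\G<\IA_N$ be rich, with word $u$. The automorphisms \eqref{eq-rich} generate a subgroup $\G^0<\G$ that is normal in $\Aut(F)$. For a free factor $A$ of rank two, let $W(A)$ be the group generated by the elements $u(a,b)$, where $(a,b)$ ranges over the bases of $A$. It is a non-trivial normal subgroup of $A$, and $\varphi(W(A))=W(\varphi(A))$ for $\varphi\in\Aut(F)$. If $A<B$ and $w\in W(A)$, then $r_w,l_w\in\G^0$. Hence $W(A)<\G^0$ by \eqref{eq-diag}.

\begin{lem}\label{lem-fixB}
If $F=B\ast\langle t\rangle$ and $\G$ is rich, then $\Fix(\G\cap C(B))=B$.
\end{lem}

\begin{proof}
Choose $w\neq 1$ with $r_w,l_w\in\G$. An element $g\notin B$ has a unique reduced form $b_0t^{e_1}b_1\cdots t^{e_n}b_n$ with $b_i\in B$, $e_i=\pm1$ and $n\geq 1$. Applying $r_w$ or $l_w$ letter by letter gives a reduced form again. If $e_1=1$ then $l_w$ changes $b_0$, and if $e_1=-1$ then $r_w$ does.
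\end{proof}

Write $F=A\ast\langle t_1\rangle\ast\cdots\ast\langle t_{N-2}\rangle$ and choose a subgroup $V<W(A)$ of rank two. Put $H_0=V$. Let $H_1,\ldots,H_k$ be the groups of left and of right transvections of $t_1,\ldots,t_{N-2}$ by elements of $V$. These groups generate a direct product $H_0\times\cdots\times H_k<\G^0$ of free groups of rank two. We call it a \emph{standard product} for $A$.

\section{Groupoids from couplings}\label{sec-groupoid}

\subsection{Local inclusions of subgroupoids}\label{subsec-local}
A \emph{$(\G_1,\G_2)$-coupling} is a standard $\sigma$-finite measure space $(\Sigma,\mu)$ with a measure preserving action of $\G_1\times\G_2$, such that each factor acts freely with a fundamental domain of finite positive measure. In this section $\G_1$ and $\G_2$ are subgroups of $\IA_N$, and $\Sigma$ is a coupling on which the whole group $\G_1\times\G_2$ acts essentially freely. We ignore null sets. This is harmless, because only countably many subgroups will ever be considered.

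Fix a fundamental domain $X$ for $\G_2$. Define the cocycle $\beta\colon\G_1\times X\to\G_2$, and a free action of $\G_1$ on $X$, by $\gamma\cdot x=(\gamma,\beta(\gamma,x))x\in X$. For a countable $\G_2$-set $\Xi$ we have $(\Sigma\times\Xi)/\G_2=X\times\Xi$, with the action $\gamma(x,\xi)=(\gamma\cdot x,\beta(\gamma,x)\xi)$. We write $[\om,\xi]$ for the class of $(\om,\xi)$, and $\mu$ for all the induced measures. An important case is $\Xi=Q:=\G_2/(\G_2\cap F)<\IO_N$, which gives
\[Z:=\Sigma/(\G_2\cap F)=X\times Q.\]
The group $Q$ acts on $Z$, commuting with $\G_1$, and $Z/Q=X$.

A non-null set $U\subset\Sigma$ is \emph{small} if its $\G_1$-translates are pairwise disjoint and so are its $\G_2$-translates. Countably many small sets cover $\Sigma$. The \emph{arrows} over $U$ are the triples $(\gamma,\lambda,\om)$ with $\om\in U$ and $(\gamma,\lambda)\om\in U$. They form a measured groupoid, with homomorphisms $\rho_1=\gamma$ and $\rho_2=\lambda$, both of trivial kernel. Through $\rho_1$ it is a restriction of the groupoid $\G_1\ltimes X$. We use two standard consequences.
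\begin{itemize}
\item \emph{Recurrence.} Every $\gamma\in\G_1$ has a positive power that is the value of $\rho_1$ on a non-null set of arrows over $U$.
\item If $H<\G_1$ is non-amenable, then $\rho_1^{-1}(H)$ is non-amenable. So it has no homomorphism with trivial kernel to an amenable group.
\end{itemize}

A property of small sets that passes to non-null subsets is said to hold \emph{at $\om$} if $\om$ lies in the essential union of the small sets that have it. If finitely many such properties hold at $\om$, they hold simultaneously at $\om$.

\begin{definition}
Let $H,H'<\Aut(F)$.
\begin{enumerate}
\item[(i)] We write $H\preceq_\om H'$ if $\rho_1^{-1}(H)\subset\rho_2^{-1}(H')$ at $\om$.
\item[(ii)] We say that $H$ is \emph{transverse} at $\om$ if $\rho_1^{-1}(H)\cap\rho_2^{-1}(F)$ consists of units at $\om$.
\item[(iii)] We set $\Fix_\om(H)=\{w\in F: H\preceq_\om C(w)\}$.
\end{enumerate}
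Exchanging $\G_1$ and $\G_2$ gives the opposite notions, which we mark by ``op''. Every result of this section has an opposite version.
\end{definition}

For $H<\G_1$, the set where $H$ is transverse is the preimage of the largest $H$-invariant subset of $Z$ on which $H$ acts freely with a measurable fundamental domain. It is invariant under $\G_2$ and under the normalizer of $H$ in $\G_1$. For $(\gamma,\lambda)\in\G_1\times\G_2$ we have
\begin{equation}\label{eq-equiv}
H\preceq_\om H'\iff \gamma H\gamma^{-1}\preceq_{(\gamma,\lambda)\om}\lambda H'\lambda^{-1}.
\end{equation}
Recurrence gives the following rule.
\begin{equation}\label{eq-power}
\text{If $H\preceq_\om H'\preceq^\op_\om H''$, then each $h\in H\cap\G_1$ has a positive power in $H''$.}
\end{equation}

For a measure preserving action of a group $H$, let $\Fin(H)$ be the essential union of the invariant sets of finite measure. The next lemma relates $\Fin$ to $\preceq_\om$; compare \cite{Sa09}.

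\begin{lem}\label{lem-fin}
Let $H,H'<\G_1$ act on $X\times\Xi$, where $\Xi$ is a countable $\G_2$-set, and let $\xi\in\Xi$.
\begin{enumerate}
\item[(i)] If $H\preceq_\om\Stab(\xi)$, then $[\om,\xi]\in\Fin(H)$.
\item[(ii)] If $[\om,\xi]\in\Fin(H)$, then $H\preceq_\om\Stab(\Xi_0)$ for some finite set $\Xi_0\ni\xi$. When $\Xi=F$ or $\Xi=Q$, this implies $H\preceq_\om\Stab(\xi)$.
\item[(iii)] If $H$ and $H'$ commute, then $\Fin(HH')=\Fin(H)\cap\Fin(H')$.
\item[(iv)] If $\mu(Y)<\infty$ and $\inf_{h\in H}\mu(hY\cap Y)>0$, then $\Fin(H)\cap Y$ is non-null.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If the inclusion holds over $U$, the $H$-saturation of the image of $U\times\{\xi\}$ meets each fiber over $X$ at most once.

(ii) An invariant set of finite measure lifts to an $(H\times\G_2)$-invariant subset of $\Sigma\times\Xi$ with finite fibers over $\Sigma$. Restrict to a small set over which the fiber is constant. The last claim follows from Lemma \ref{lem-free}(iii) when $\Xi=F$, and from torsion-freeness when $\Xi=Q$.

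(iii) Let $Y\subset\Fin(H)$ be $H'$-invariant and of finite measure. The projection of $1_Y$ to the $H$-invariant vectors of $L^2$ is $HH'$-invariant and positive on $Y$. So $Y\subset\Fin(HH')$. The other inclusion is clear.

(iv) The vector of least norm in the closed convex hull of the orbit of $1_Y$ is invariant and has positive inner product with $1_Y$.
\end{proof}

\begin{lem}\label{lem-fix}
Let $H<\G_1$. For almost every $\om$, the set $P=\Fix_\om(H)$ is a finitely generated root-closed subgroup of $F$, and $H\preceq_\om C(P)$. If $H'<\G_1$ normalizes $H$, then $H'\preceq_\om\Stab(P)$.
\end{lem}

\begin{proof}
Enumerate $P$ as $w_1,w_2,\ldots$ and let $P_n=\Fix(C(\{w_1,\ldots,w_n\}))$. Then $H\preceq_\om C(\{w_1,\ldots,w_n\})=C(P_n)$, so $P_n\subset P$. Thus $P$ is the increasing union of the $P_n$, and it equals one of them by Lemma \ref{lem-free}(i). By \eqref{eq-equiv},
\begin{equation}\label{eq-fixequiv}
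\Fix_{(\gamma,\lambda)\om}(\gamma H\gamma^{-1})=\lambda(\Fix_\om(H)).
\end{equation}
Applying this over a small set on which $P$ is constant proves the last assertion.
\end{proof}

\subsection{Commuting subgroups and fixed elements}
The first lemma adapts Adams' argument \cite{Ad94}. For a finitely generated free group $\mathbb F$ we write $\overline{\mathbb F}=\mathbb F\cup\partial\mathbb F$.

\begin{lem}\label{lem-adams}
Let $H=H_1\times\cdots\times H_r<\G_1$ be a product of non-abelian free groups, and let $X_0\subset X$ be $H$-invariant. Suppose that there is a measurable map $\nu\colon X_0\to\Prob(\partial F)$ with $\nu(h\cdot x)=\beta(h,x)\nu(x)$ for all $h\in H$. Then $H$ is transverse almost everywhere on $\Sigma_0=\G_2X_0$.
\end{lem}

\begin{proof}
Let $Z_0=X_0\times Q$ and $F'=\G_2\cap F$. Fix $i$, embed $H_i$ in a finitely generated free group $\mathbb F$, and let $H$ act on $\overline{\mathbb F}$ through $H_i$.

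We first construct an $H$-equivariant map $Z_0\to\Prob(\overline{\mathbb F})$. Extend $\nu$ to an $H$-invariant, $\G_2$-equivariant map on $\Sigma_0$. Since $H$ has a fundamental domain in $\Sigma_0$, there is an $H$-equivariant map $\ell\colon\Sigma_0\to H_i$. With $m_n\colon\partial F\to\Prob(F')$ as in Section \ref{sec-pre}, put
\[\kappa_n(\om)=\int_{\partial F}\sum_{w\in F'}m_n(\xi)(w)\,\delta_{\ell(w^{-1}\om)}\;d\nu(\om)(\xi).\]
These maps are $H$-equivariant and asymptotically $F'$-invariant. A weak$^*$ cluster point therefore descends to $Z_0$.

Let $Z_1\subset Z_0$ be the largest $H$-invariant set that has an equivariant map to the non-empty finite subsets of $\mathbb F$. It is $Q$-invariant, so its complement has the form $X_1\times Q$. A measure that charges $\mathbb F$ determines a finite subset of $\mathbb F$, namely its atoms of largest mass there. A measure on $\partial\mathbb F$ that is not supported on two points determines a non-zero measure on $\mathbb F$, by taking medians of triples. Hence every equivariant map $X_1\times Q\to\Prob(\overline{\mathbb F})$ takes values in measures supported on at most two points of $\partial\mathbb F$.

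Convex combinations of equivariant maps are equivariant, so one of these maps has an essentially largest support. This support is $Q$-invariant, and so it descends to $X_1$. Integrating the uniform measure on it over $X_1$ gives a finite $H_i$-invariant measure on $\partial\mathbb F$. As $H_i$ is non-abelian, this measure is zero. Thus $X_1$ is null.

Now compose with an $H_i$-equivariant map $\mathbb F\to H_i$, and take the product over $i$. We obtain an equivariant map from $Z_0$ to the non-empty finite subsets of $H$. The torsion-free group $H$ acts freely on this countable set. So it acts on $Z_0$ freely and with a fundamental domain.
\end{proof}

\begin{prop}\label{prop-fix}
Let $H,H'<\G_1$ be commuting subgroups, where $H'$ is a finite direct product of non-abelian free groups. For almost every $\om$ at which $H'$ is not transverse, the group $\Fix_\om(H)$ is non-trivial.
\end{prop}

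\begin{proof}
Let $\Sigma_0$ be the set where $H'$ is not transverse and $\Fix_\om(H)$ is trivial. It is invariant under $HH'\times\G_2$. Suppose that it is non-null, put $X_0=X\cap\Sigma_0$, and fix a small set $U\subset X_0$. By a triple we mean an ordered triple of distinct points of $\partial F$.

\medskip\noindent
\emph{Step 1. There are a finite set $\Theta$ and a compact set $K$ of triples such that, for every $g\in H$,}
\begin{equation}\label{eq-triple}
\mu\{x\in X_0:\beta(g,x)\Theta\cap K=\emptyset\}<\mu(U)/2.
\end{equation}

Let $H'$ act on $X_0\times(\partial F)^{H'}$ by
\[b\,(x,(\eta_a)_a)=(b\cdot x,(\beta(b,x)\eta_{ab})_a).\]
Let $\mathcal M$ be the set of invariant measures that project to $\mu|_{X_0}$. Viewed as a set of maps $X_0\to\Prob((\partial F)^{H'})$, it is weak$^*$ compact.

If $\nu\in\mathcal M$, then $\nu$-almost every $\eta$ takes at least three values. Indeed, otherwise we could average the uniform measures on the value sets of size at most two. This would give an equivariant map to $\Prob(\partial F)$ on a non-null invariant subset of $X_0$, contrary to Lemma \ref{lem-adams}.

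Fix a metric on $\partial F$ and an exhaustion of $H'$ by finite sets $I_n$. Let $O_n$ be the open set of those $\eta$ for which three of the points $\eta_a$, $a\in I_n$, are at pairwise distances greater than $1/n$. The functions $\nu\mapsto\nu(X_0\times O_n)$ are lower semicontinuous on $\mathcal M$ and increase to $\mu(X_0)$. By compactness there is one $n$ such that
\[\nu(X_0\times O_n)>\mu(X_0)-\mu(U)/4\quad\text{for all }\nu\in\mathcal M.\]
Let $K$ be the set of triples with pairwise distances at least $1/n$.

Fix $\xi_0\in\partial F$. Given $g\in H$, define
\[\eta_a(x)=\beta(a,x)^{-1}\beta(g,g^{-1}a\cdot x)\,\xi_0\qquad(a\in H').\]
The cocycle identity gives $\eta_a(b\cdot x)=\beta(b,x)\eta_{ab}(x)$. So the image of $\mu|_{X_0}$ under $x\mapsto(x,\eta(x))$ belongs to $\mathcal M$. Since $g$ commutes with $a$, we also have
\[\eta_a(g\cdot x)=\beta(a,g\cdot x)^{-1}\beta(g,a\cdot x)\,\xi_0=\beta(g,x)\beta(a,x)^{-1}\xi_0.\]
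Thus, outside a set of measure less than $\mu(U)/4$, the automorphism $\beta(g,x)$ sends into $K$ some triple formed from the points $\beta(a,x)^{-1}\xi_0$ with $a\in I_n$. These points do not depend on $g$. Outside another set of measure less than $\mu(U)/4$, they lie in a fixed finite subset of $\partial F$. Let $\Theta$ be the set of triples from that subset. This proves \eqref{eq-triple}.

\medskip\noindent
\emph{Step 2. There are $\delta>0$ and finite sets $W_1,W_2\subset F\setminus\{1\}$ such that, for every $g\in H$,}
\[\mu\{x\in X_0:\beta(g,x)(W_1)\cap W_2\neq\emptyset\}\geq\delta/2.\]

The groupoid $\rho_1^{-1}(H')\cap\rho_2^{-1}(F)$ is an equivalence relation on $U$. Its classes are infinite, since $H'$ would be transverse on a transversal for the finite classes. Put $M=4|\Theta|$. By \cite[Proposition 7.4]{KM04}, this relation contains the graph of a measure preserving transformation $\sigma$ of $U$ whose orbits all have size $M$. For $0<j<M$ write
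\[\sigma^jx=a_j(x)\cdot x,\qquad w_j(x)=\beta(a_j(x),x)\in F,\]
with $a_j(x)\in H'\setminus\{1\}$. Since $\rho_2$ has trivial kernel, $w_j(x)\neq 1$.

Set $\delta=\mu(U)/(2M|\Theta|)$. Choose finite sets $I\subset H'$ and $W_1\subset F\setminus\{1\}$ that contain all $a_j(x)$ and all $w_j(x)$, respectively, for $x$ outside a set of measure $\delta/4$. Then choose a finite set $\Psi\subset\G_2$ that contains $\beta(a,y)$ for all $a\in I$, for $y$ outside a set of measure $\delta/4$. None of these choices involves $g$.

Let $g\in H$. By Step 1 there is $\tau\in\Theta$ such that $Y=\{x\in U:\beta(g,x)\tau\in K\}$ has measure at least $\mu(U)/(2|\Theta|)$. By the Cauchy--Schwarz inequality,
\[\sum_{j=0}^{M-1}\mu(Y\cap\sigma^{-j}Y)=\frac1M\int_U\Big(\sum_{j=0}^{M-1}1_Y\circ\sigma^j\Big)^2d\mu\geq\frac{M\mu(Y)^2}{\mu(U)}\geq 2\mu(Y).\]
Hence $\mu(Y\cap\sigma^{-j}Y)\geq\delta$ for some $0<j<M$. On a subset of $Y\cap\sigma^{-j}Y$ of measure at least $\delta/2$, we have
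\[a:=a_j(x)\in I,\qquad w:=w_j(x)\in W_1,\qquad\psi:=\beta(a,g\cdot x)\in\Psi.\]
For such $x$ put $\varphi=\beta(g,x)$ and $\varphi'=\beta(g,a\cdot x)$. The relation $ga=ag$ gives $\varphi'w=\psi\varphi$, that is,
\[\varphi'=\psi\,\varphi(w)^{-1}\varphi.\]
Both $\varphi\tau$ and $\varphi'\tau$ lie in $K$, so $\varphi(w)^{-1}K$ meets the compact set $\Psi^{-1}K$. As $F$ acts properly on triples, $\varphi(w)$ belongs to a finite set $W_2\subset F\setminus\{1\}$ that depends only on $K$ and $\Psi$. This proves Step 2.

\medskip
Apply Lemma \ref{lem-fin}(iv) to the subset $X_0\times(W_1\cup W_2)$ of $X\times F$, and then apply Lemma \ref{lem-fin}(ii). It follows that $\Fix_\om(H)$ is non-trivial on a non-null subset of $\Sigma_0$, which is a contradiction.
\end{proof}

\subsection{Products of maximal dimension}
We recall what we need from Gaboriau's theory \cite[Sections 2 and 3]{Ga02}. Let a group $L$ act freely on a finite measure space $X_0$, preserving the measure. Suppose that $L$ acts on a measurable field of countable contractible simplicial complexes over $X_0$, with a fundamental domain for the set of vertices. An invariant subfield $S$ is \emph{uniformly locally bounded} (ULB) if its vertices have a fundamental domain of finite measure and lie in boundedly many simplices. The $\ell^2$-Betti numbers of the field can be computed from any exhaustion by ULB subfields, and they equal $\mu(X_0)\,b^{(2)}_n(L)$ \cite[Proposition 3.9, Theorem 3.13 and Corollary 3.16]{Ga02}.

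Suppose now that the complexes have dimension $k$. For a $k$-simplex $s$ of the fiber $S_x$, let $h_S(x,s)$ be the squared norm of the projection of $\delta_s$ to the space of $\ell^2$ $k$-cycles of $S_x$. Set $h_S=0$ off $S$. There are no boundaries in degree $k$, so the quoted results give
\begin{equation}\label{eq-gab}
\sup_{S\ \mathrm{ULB}}\int_{\{k\text{-simplices}\}/L}h_S\,d\mu=\mu(X_0)\,b_k^{(2)}(L).
\end{equation}

\begin{prop}\label{prop-dim}
Let $L=L_1\times\cdots\times L_k<\G_1$ be a product of $k=2N-4$ finitely generated non-abelian free groups, and let $P<\G_1$ commute with $L$. Then $P\preceq_\om F$ for almost every $\om$ at which $L$ is transverse.
\end{prop}

\begin{proof}
Let $\Sigma_0$ be the set where $L$ is transverse and $P\preceq_\om F$ fails. It is invariant under $PL\times\G_2$. Suppose that it is non-null, and put $X_0=X\cap\Sigma_0$ and $Z_0=X_0\times Q$. By transversality there is an $L$-equivariant map $\ell=(\ell_1,\ldots,\ell_k)\colon Z_0\to L$.

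Let $PL$ act on $X_0\times E$ through $\beta$ and the action of $Q$ on the complex $E$ of Section \ref{sec-pre}. The simplices of each dimension form countably many copies of $Z_0$, so \eqref{eq-gab} applies to $L$. The ULB subfields form a directed family, and $h_S$ increases with $S$. Hence the essential supremum $h$ of the functions $h_S$ satisfies
\[\int_{\{k\text{-simplices}\}/L}h\,d\mu=\mu(X_0)\prod_{i=1}^k(\operatorname{rank}L_i-1)\in(0,\infty).\]
Since $P$ commutes with $L$, it permutes the ULB subfields. Thus $h$ is $PL$-invariant. Intersect a suitable set $\{h>\epsilon\}$ with one copy of $Z_0$. This gives a $PL$-invariant set $Z_1\subset Z_0$ such that $Y=Z_1\cap\ell^{-1}(1)$ has finite positive measure. In particular $P$ preserves the finite measure on $Z_1/L\cong Y$.

We claim that the maps $z\mapsto\ell(pz)$ on $Y$, for $p\in P$, are uniformly tight. If not, there are $i$, $\delta>0$ and $p_n\in P$ with
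\[\mu\{z\in Y:|\ell_i(p_nz)|\geq n\}\geq\delta\quad\text{for all }n.\]
After passing to a subsequence, the maps $z\mapsto\delta_{\ell_i(p_nz)}$ converge weak$^*$ to a map $Z_1\to\Prob(\overline{L_i})$. Let $\nu(z)$ be the restriction of the limit measure to $\partial L_i$. Then $\nu$ is $L$-equivariant and is not almost everywhere zero.

For $q\in Q$, the function $e_q(z)=\ell_i(z)^{-1}\ell_i(qz)$ is $L$-invariant, and
\[\ell_i(p_nqz)=\ell_i(p_nz)\,e_q(p_nz).\]
The distribution of $e_q(p_nz)$, for $z\in Y$, does not depend on $n$. Right multiplication by bounded elements does not affect convergence to $\partial L_i$. Therefore $\nu(qz)=\nu(z)$ whenever $z$ and $qz$ both lie in $Z_1$. So $\nu$ descends to the image of $Z_1$ in $X_0$. Its integral there is a non-zero finite $L_i$-invariant measure on $\partial L_i$, which is impossible. This proves the claim.

By the claim there is a finite set $\Psi\subset L$ containing $1$ such that $\mu(pY\cap\Psi Y)\geq\mu(Y)/2$ for all $p\in P$. Apply Lemma \ref{lem-fin}(iv) to $\Psi Y$, and then Lemma \ref{lem-fin}(ii) with $\Xi=Q$. We find that $P\preceq_\om F$ on a non-null subset of $\Sigma_0$, a contradiction.
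\end{proof}

\section{Tautness of rich subgroups}\label{sec-taut}

The following notion appears in \cite{Ki11}, and under this name in \cite{BFS13}.

\begin{definition}
A subgroup $\G$ of a countable group $G$ is \emph{taut} relative to $G$ if the following two conditions hold.
\begin{enumerate}
\item Every $(\G,\G)$-coupling has a measurable equivariant map to $G$, where $\G\times\G$ acts on $G$ by left and right multiplication.
\item Every non-trivial element of $G$ has infinitely many $\G$-conjugates.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm-taut}
Let $\G_1,\G_2<\IA_N$ be rich, and let $\Sigma$ be a $(\G_1,\G_2)$-coupling. There is a measurable map $\Phi\colon\Sigma\to\Aut(F)$ such that
\[\Phi((\gamma,\lambda)\om)=\lambda\,\Phi(\om)\,\gamma^{-1}\quad\text{for all }(\gamma,\lambda)\in\G_1\times\G_2\text{ and almost all }\om.\]
Moreover, every rich subgroup of $\IA_N$ is taut relative to $\Aut(F)$.
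\end{theorem}

The proof is completed in Subsection \ref{subsec-proof}.

\subsection{A complex for rich subgroups}
Let $\calt$ be the graph whose vertices are the free factors of $F$ of rank $N-1$ (the subgroups themselves, not their conjugacy classes). Join $B$ to $tBt^{-1}$ whenever $F=B\ast\langle t\rangle$. Recall that, given one such $t$, the others are the elements $bt^{\pm1}b'$ with $b,b'\in B$. So the component of $B$ is the Bass--Serre tree of the HNN extension $F=B\ast_{\{1\}}$, and its vertices are the conjugates of $B$. The group $\Aut(F)$ acts on the forest $\calt$. The subgroup $F$ preserves each component and acts on it with trivial edge stabilizers.

For a component $T$ and any vertex $B$ of $\calt$, let $\Min_T(B)$ be the minimal $B$-invariant subtree of $T$. If $B\in T$, this is the vertex $B$. Otherwise $B$ is not elliptic in $T$, and $\Min_T(B)$ is the union of the axes of its hyperbolic elements.

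The next lemma detects edges of $\calt$.

\begin{lem}\label{lem-edge}
Let $P,P'<F$ be finitely generated and non-abelian. Suppose that a group $J<C(P)\cap\Stab(P')$ has non-amenable image in $\Aut(P')$ and finite image in $\Out(P')$.
\begin{enumerate}
\item[(i)] The group $P$ is contained in a proper free factor.
\item[(ii)] If $P$ and $P'$ are vertices of $\calt$, then they are adjacent.
\end{enumerate}
\end{lem}

\begin{proof}
We may pass to finite index subgroups of $J$ freely. So assume that each $\varphi\in J$ acts on $P'$ as conjugation by an element $c(\varphi)\in P'$. The group $c(J)$ is non-amenable.

Suppose that there is no non-trivial free splitting in which both $P$ and $P'$ are elliptic. Let $T$ be the tree given by Theorem \ref{thm-jsj} for $\{P,P'\}$. The groups $P$ and $P'$ fix unique vertices $v$ and $v'$. We may assume that $J$ acts on $G_v$ and on $G_{v'}$ by conjugations. Non-abelian subgroups of $F$ have trivial centralizer. So $\varphi\in J$ is the identity on $G_v$ and is conjugation by $c(\varphi)$ on $G_{v'}$. In particular $v\neq v'$. The automorphism of $T$ realizing $\varphi$ fixes $v$ and $v'$, hence the last edge $e$ of $[v,v']$. Thus $c(J)$ normalizes the infinite cyclic group $G_e$, which is impossible. So a free splitting with $P$ and $P'$ elliptic exists, and (i) follows.

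In case (ii), $P$ and $P'$ are vertex groups of this splitting. They are conjugate because $2(N-1)>N$, and distinct because $c(J)\neq 1$. Write $F=P\ast\langle t\rangle$ and $P'=gPg^{-1}$, where $g=b_0t^{e_1}b_1\cdots t^{e_n}$ is reduced and $n\geq 1$. We may assume that $e_1=1$, and that every $\varphi\in J$ has the form $t\mapsto ptq$ with $p,q\in P$.

Since $\varphi(g)\in gP$, comparing reduced forms gives $p=1$. Suppose that $n\geq 2$. If $e_2=1$, the same comparison gives $q=1$. If $e_2=-1$, it shows that $q$ commutes with $b_1\neq 1$. In both cases $J$ is cyclic, a contradiction. Hence $n=1$.
\end{proof}

\begin{prop}\label{prop-forest}
Let $\theta$ be an automorphism of $\calt$ such that
\[\theta(\Min_T(B))=\Min_{\theta(T)}(\theta(B))\]
for every component $T$ and every vertex $B$. Then $\theta$ is induced by a unique element of $\Aut(F)$.
\end{prop}

\begin{proof}
Each component $T$ is obtained from the Cayley tree of some basis by collapsing all edges except those with one given label. An oriented edge $e$ of $T$ therefore determines a clopen set $\hs(e)\subset\partial F$, consisting of the ends that lie beyond $e$. We call it a \emph{half-space} of $T$. It is the set of accumulation points of $\{g\in F: gv\text{ lies beyond }e\}$, for any vertex $v\in T$, so it does not depend on the basis.

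Half-spaces are closed under complementation, and they include the cylinders of every basis. The collapse sends the minimal subtree of $B$ in the Cayley tree onto $\Min_T(B)$. Hence $\partial B\subset\hs(e)$ if and only if $\Min_T(B)$ lies beyond $e$. The hypothesis now gives
\begin{equation}\label{eq-half}
\partial B\subset\hs(e)\iff\partial\theta(B)\subset\hs(\theta(e)).
\end{equation}

Every non-empty open subset of $\partial F$ contains $\partial B$ for some vertex $B$, as one sees by conjugating any vertex by a high power of a suitable element. By \eqref{eq-half}, a finite intersection $\bigcap_j\hs(e_j)$ is therefore empty exactly when $\bigcap_j\hs(\theta(e_j))$ is empty. Thus $\hs(e)\mapsto\hs(\theta(e))$ extends to an automorphism of the Boolean algebra of clopen sets. By Stone duality it is induced by a homeomorphism $f$ of $\partial F$. Every closed set is the intersection of the half-spaces containing it, so $f(\partial B)=\partial\theta(B)$.

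Let $\mathbb A$ be the group of homeomorphisms of $\partial F$ that preserve, for each component $T$, the family of half-spaces of $T$. It contains $F$ and is normalized by $f$. We claim that $\mathbb A=F$.

Let $g\in\mathbb A$ and fix a basis $x_1,\ldots,x_N$. For each $i$, the map $g$ permutes the half-spaces cut off by $x_i$-edges, preserving inclusions and complements. So $g$ comes from an automorphism of the Cayley tree that preserves labels, though possibly not orientations. Let $O\subset\partial F$ be the set of reduced words beginning with $x_1^{-1}$ or with $x_2$. Blow up each vertex of the Cayley tree to an edge separating these two directions from the others, and collapse all the old edges. The result is the component of $\langle x_1x_2,x_3,\ldots,x_N\rangle$ in $\calt$. Its half-spaces are thus the sets $wO$, $w\in F$, and their complements.

A union of between $2$ and $2N-2$ directions at a vertex determines that vertex. Since $2N-2>2$, it follows that $g(wO)=g(w)O$. So $g$ sends the direction $x_2$ at $w$ to the direction $x_2$ at $g(w)$. Permuting the basis gives the same conclusion for every $x_i$. Hence $g\in F$, which proves the claim.

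Conjugation by $f$ thus defines an element $\Phi\in\Aut(F)$. The homeomorphisms $f$ and $\Phi$ agree on the attracting points of elements of $F$, and hence everywhere. As $B$ is the stabilizer of $\partial B$ in $F$, we obtain $\Phi(B)=\theta(B)$. Finally, an automorphism acting trivially on $\calt$ fixes every half-space, so it is trivial.
\end{proof}

\subsection{Geometric subgroupoids}\label{subsec-geom}
In this subsection $\G_1$ and $\G_2$ are rich, and $\Sigma$ is as in Subsection \ref{subsec-local}. The groups $\G^0$ and $W(A)$ are those attached to $\G_1$. All statements are for almost every $\om$, and all have opposite versions. We begin by locating the inner automorphisms.

\begin{lem}\label{lem-product}
Let $D=H_0\times\cdots\times H_k<\G_1$ be a product of finitely generated non-abelian free groups, and put $D_i=\prod_{j\neq i}H_j$. There is an index $i$, depending on $\om$, such that:
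\begin{enumerate}
\item[(i)] $D_i$ is transverse at $\om$, and $H_i\preceq_\om F$;
\item[(ii)] $\rho_1^{-1}(D)\cap\rho_2^{-1}(F)\subset\rho_1^{-1}(H_i)$ at $\om$.
\end{enumerate}
\end{lem}

\begin{proof}
First, $D$ is nowhere transverse. Indeed, if it were transverse at $\om$, then so would be $D_0$, and Proposition \ref{prop-dim} would give $H_0\preceq_\om F$. By recurrence this contradicts the transversality of $D$.

Suppose that, on a non-null set, no $D_i$ is transverse. By Proposition \ref{prop-fix}, all the groups $P_i=\Fix_\om(H_i)$ are non-trivial there. By Lemma \ref{lem-fix}, we can choose a small subset $U$ on which the $P_i$ are constant and over which, for all $i$,
\[\rho_1^{-1}(H_i)\subset\rho_2^{-1}(C(P_i)),\qquad\rho_1^{-1}(D)\subset\rho_2^{-1}(\Stab(P_i)).\]
Since $D$ is not transverse, some $w\in F\setminus\{1\}$ is the value of $\rho_2$ on a non-null set of arrows of $\rho_1^{-1}(D)$. By Lemma \ref{lem-free}(ii), $w$ lies in every $P_i$. By Lemma \ref{lem-fin}(i) and (iii), the group $D$ then has an invariant set of finite positive measure in $X\times(F\setminus\{1\})$. The attracting points of the elements in its finite fibers give an equivariant map to $\Prob(\partial F)$. By Lemma \ref{lem-adams}, $D$ is transverse on a non-null set, which we have excluded.

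Thus some $D_i$ is transverse at $\om$, and then $H_i\preceq_\om F$ by Proposition \ref{prop-dim}. This proves (i).

For (ii), take a small set $U$ over which both assertions of (i) hold. Let $Y\subset Z$ be the $H_i$-saturation of the image of $U$. It has finite measure, by the proof of Lemma \ref{lem-fin}(i). It lies in a set on which $D_i$ acts freely with a fundamental domain. Hence, for $z\in Y$, the set
\[R(z)=\{d\in D_i:dz\in Y\}\]
is finite and non-empty. The function $R$ is $H_i$-invariant. After partitioning $U$, we may assume that it has a constant value $R_0$ on the image of $U$. Consider an arrow with $\rho_2\in F$ and $\rho_1=hd$, where $h\in H_i$ and $d\in D_i$. If $z$ is the image of its source, then
\[R_0=R(hdz)=R(dz)=R(z)d^{-1}=R_0d^{-1}.\]
As $D_i$ is torsion-free, $d=1$.
\end{proof}

\begin{lem}\label{lem-vertical}
If $A$ is a free factor of rank two, then $A\preceq_\om F$.
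\end{lem}

\begin{proof}
Let $D$ be a standard product for $A$, and let $i$ be the index given by Lemma \ref{lem-product}. Suppose that $i\neq 0$. Then $H_i=\{r_w:w\in V\}$ for some decomposition $F=B\ast\langle t\rangle$ with $V<B$. The conjugate $tDt^{-1}$ lies in $\G^0<\G_1$. By \eqref{eq-diag}, $H_i$ is a diagonal subgroup of $tH_0t^{-1}\times tH_it^{-1}$. So it lies in $tDt^{-1}$ and meets each factor of this product trivially. Since $H_i\preceq_\om F$, recurrence contradicts Lemma \ref{lem-product}(ii) for $tDt^{-1}$.

Hence $i=0$, and $D_0$ is transverse at $\om$. The group $\G_1\cap A$ commutes with $D_0$, so Proposition \ref{prop-dim} applies.
\end{proof}

For a finitely generated subgroup $P<F$, set
\[\theta_\om(P)=\Fix_\om(\G_1\cap C(P)),\qquad\theta^\op_\om(P)=\Fix^\op_\om(\G_2\cap C(P)).\]
Both maps preserve inclusions. Lemma \ref{lem-fix} and \eqref{eq-fixequiv} give
\begin{gather}
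C(P)\preceq_\om C(\theta_\om(P)),\qquad\Stab(P)\preceq_\om\Stab(\theta_\om(P)),\label{eq-CS}\\
\theta_{(\gamma,\lambda)\om}(\gamma(P))=\lambda(\theta_\om(P)).\label{eq-theta}
\end{gather}

\begin{lem}\label{lem-inverse}
Let $B$ be a vertex of $\calt$ and put $P=\theta_\om(B)$.
\begin{enumerate}
\item[(i)] The group $P$ is non-abelian, and $A\preceq_\om P$ for every free factor $A<B$ of rank two.
\item[(ii)] We have $\theta^\op_\om(P)=B$. In particular $C(P)\preceq^\op_\om C(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A<B$ be a free factor of rank two. The non-abelian free group $W(A)<\G_1$ commutes with $C(B)$. It is nowhere transverse, by Lemma \ref{lem-vertical} and recurrence. So $P\neq 1$ by Proposition \ref{prop-fix}. Since $A<\Stab(B)$, Lemma \ref{lem-vertical} and \eqref{eq-CS} give
\[A\preceq_\om F\cap\Stab(P)=P.\]
Thus, at $\om$, the map $\rho_2$ sends the non-amenable groupoid $\rho_1^{-1}(W(A))$ into $\G_2\cap P$ with trivial kernel. Hence $\G_2\cap P$ is non-abelian, which proves (i).

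The same arrows show that $\G_2\cap P$ is not op-transverse at $\om$. By the opposite version of Proposition \ref{prop-fix}, the group $B'=\theta^\op_\om(P)$ is non-trivial. We have
\[C(B)\preceq_\om C(P)\preceq^\op_\om C(B').\]
By \eqref{eq-power} and Lemma \ref{lem-free}(iii), the group $\G_1\cap C(B)$ fixes $B'$ pointwise. So $B'<B$ by Lemma \ref{lem-fixB}.

On the other hand,
\[W(A)\preceq_\om\Stab(P)\preceq^\op_\om\Stab(B').\]
So each element of $W(A)$ has a positive power in $F\cap\Stab(B')=B'$. As $B'$ is root-closed, $W(A)<B'$, and then $A<B'$ by Lemma \ref{lem-free}(ii). The groups $A$ generate $B$, so $B'=B$.
\end{proof}

\begin{lem}\label{lem-auto}
The map $\theta_\om$ is an automorphism of $\calt$, with inverse $\theta^\op_\om$.
\end{lem}

\begin{proof}
Let $F=B\ast\langle t\rangle$ and $B'=tBt^{-1}$. Put $P=\theta_\om(B)$ and $P'=\theta_\om(B')$. We first check that $P$ and $P'$ satisfy the hypothesis of Lemma \ref{lem-edge}.

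Choose a free factor $A<B$ of rank two, and let $R=\{r_w:w\in W(A)\}<\G_1$. Then $R<C(B)\cap\Stab(B')$, so $R\preceq_\om C(P)\cap\Stab(P')$ by \eqref{eq-CS}. Let $\Xi$ be the set of $F$-conjugacy classes of finite tuples in $F$, and let $\xi$ be the class of a generating tuple of $P'$. By \eqref{eq-diag}, $R$ lies in the product of the commuting subgroups $tW(A)t^{-1}$ and $\G_1\cap C(B')$ of $\G_1$. These satisfy
\[tW(A)t^{-1}\preceq_\om F<\Stab(\xi),\qquad C(B')\preceq_\om C(P')<\Stab(\xi).\]
By Lemma \ref{lem-fin}, $R\preceq_\om\Stab(\Xi_0)$ for a finite set $\Xi_0\ni\xi$.

Take a small set on which $P$, $P'$ and $\Xi_0$ are constant, and over which these inclusions hold, together with the inclusion $C(P')\preceq^\op_\om C(B')$. Let $J$ be the group generated by the essential values of $\rho_2$ on $\rho_1^{-1}(R)$. Then $J<C(P)\cap\Stab(P')$. A finite index subgroup of $J$ fixes $\xi$, so it acts on $P'$ by conjugations by elements of $F\cap\Stab(P')=P'$. Thus $J$ has finite image in $\Out(P')$.

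An arrow in the kernel of $\rho_1^{-1}(R)\to J\to\Aut(P')$ has $\rho_1\in R\cap C(B')$. This intersection is trivial, since $r_w$ acts on $B'$ as conjugation by $twt^{-1}$. As $R$ is non-amenable, so is the image of $J$ in $\Aut(P')$. The hypothesis of Lemma \ref{lem-edge} is verified.

By Lemma \ref{lem-edge}(i), $\theta_\om(B)$ is contained in a vertex $B_1$ of $\calt$. By symmetry, $\theta^\op_\om(B_1)$ is contained in a proper free factor. It also contains $\theta^\op_\om\theta_\om(B)=B$, and the only proper free factor containing $B$ is $B$ itself. So $\theta^\op_\om(B_1)=B$, and the opposite version of Lemma \ref{lem-inverse}(ii) gives $\theta_\om(B)=B_1$. Hence $\theta_\om$ and $\theta^\op_\om$ are mutually inverse permutations of the vertices. Both preserve adjacency by Lemma \ref{lem-edge}(ii).
\end{proof}

\begin{lem}\label{lem-min}
For every component $T$ and every vertex $B$ of $\calt$,
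\[\theta_\om(\Min_T(B))=\Min_{\theta_\om(T)}(\theta_\om(B)).\]
\end{lem}

\begin{proof}
This is clear if $B\in T$, so assume that $B$ is not elliptic in $T$. Let $\mathcal W$ be the set of elements that are hyperbolic in $T$ and lie in $W(A)$ for some free factor $A<B$ of rank two.

The set $\mathcal W$ is non-empty. Otherwise, because edge stabilizers are trivial, each $W(A)$ would fix a unique vertex of $T$, and $A$ would fix it too. The elements of a basis of $B$ and their pairwise products would then be elliptic, and so would $B$ \cite[I.6.5]{Se80}. The convex hull of the axes of the elements of $\mathcal W$ is $B$-invariant, so it contains $\Min_T(B)$.

Let $v\in\mathcal W$, and let $e$ be an oriented edge on its axis. By Lemma \ref{lem-inverse}(i), we may work over a small set on which $e'=\theta_\om(e)$ and $B'=\theta_\om(B)$ are constant, and over which $\rho_1^{-1}(\langle v\rangle)\subset\rho_2^{-1}(B')$. Recurrence gives an arrow $(v^n,w,\om)$ with $n\geq 1$ and $w\in B'$. Let $\om'$ be its range. By \eqref{eq-theta},
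\[\theta_{\om'}(e)=e',\qquad\theta_{\om'}(v^ne)=we'.\]
The edges $e$ and $v^ne$ are distinct and coherently oriented. Since $\theta_{\om'}$ is an automorphism of $\calt$, the same holds for $e'$ and $we'$. Therefore $w$ is hyperbolic and $e'$ lies on its axis \cite[I.6.4]{Se80}. So $e'$ lies in the minimal subtree of $B'$.

Taking convex hulls, we obtain $\theta_\om(\Min_T(B))\subset\Min_{\theta_\om(T)}(\theta_\om(B))$. The opposite version gives the reverse inclusion.
\end{proof}

\subsection{Proof of tautness}\label{subsec-proof}

\begin{proof}[Proof of Theorem \ref{thm-taut}]
Let $\G$ be rich, and suppose that $\varphi\in\Aut(F)$ has finitely many $\G$-conjugates. Then $\varphi$ fixes a positive power of each element of $\G^0\cap F$, and hence fixes $\G^0\cap F$ pointwise. This is a non-trivial normal subgroup of $F$, so $\Fix(\varphi)=F$ by Lemma \ref{lem-free}. This proves condition (2) of tautness.

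Assume first that $\G_1\times\G_2$ acts essentially freely on $\Sigma$. By Lemmas \ref{lem-auto} and \ref{lem-min} and Proposition \ref{prop-forest}, for almost every $\om$ the map $\theta_\om$ is induced by a unique element $\Phi(\om)\in\Aut(F)$. The map $\Phi$ is measurable, since $\calt$ and $\Aut(F)$ are countable. It is equivariant by \eqref{eq-theta} and uniqueness.

In general, let $\Omega$ be a free p.m.p.\ $(\G_1\times\G_2)$-space, and let $\Phi$ be the map just constructed for the coupling $\Sigma\times\Omega$. The function
\[(\om,y,y')\mapsto\Phi(\om,y)^{-1}\Phi(\om,y')\]
descends to the finite measure space $(\Sigma\times\Omega\times\Omega)/\G_2$. Its distribution is invariant under conjugation by $\G_1$. By the first paragraph, this distribution is concentrated at the identity. So $\Phi$ does not depend on $y$, and it descends to $\Sigma$.

Taking $\G_1=\G_2$ and the map $\om\mapsto\Phi(\om)^{-1}$ gives condition (1) of tautness.
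\end{proof}

\section{Applications to $ME$ and $OE$ superrigidity}\label{sec-appl}

The passage from tautness to superrigidity is due to Furman \cite{Fu99a,Fu99b,Fu01}. For the form in which we use it, see \cite[Theorem 3.5 and Section 3.2]{Ki11} and \cite[Section 6]{CK15}.

\begin{theorem}\label{thm-furman}
Let $\G$ be taut relative to a countable group $G$.
\begin{enumerate}
\item[(i)] Every countable group measure equivalent to $\G$ has a homomorphism to $G$ with finite kernel and with image commensurable with $\G$.
\item[(ii)] Every free, ergodic, p.m.p.\ action of $\G$ is stably $OE$-superrigid.
\item[(iii)] If $\G$ is a lattice in a locally compact, second countable group $H$, then the inclusion $\G\to G$ extends to a continuous homomorphism $H\to G$ with compact kernel, whose image contains $\G$ with finite index.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
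Combine Theorem \ref{thm-taut} with Theorem \ref{thm-furman} for $G=\Aut(F)$. In Theorem \ref{main2}(ii), the required subgroup is the preimage of $\G$ under $H\to\Aut(F)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
Commensurable groups are measure equivalent, which gives one implication. Conversely, suppose that $\G_1$ and $\G_2$ are measure equivalent. They are torsion-free, so by Theorem \ref{main2} they have isomorphic finite index subgroups. A finite index subgroup of a rich subgroup of $\IA_N$ has cohomological dimension exactly $2N-3$. The lower bound comes from a standard product, and the upper bound from Theorem \ref{thm-bbm}. Hence $N_1=N_2$.

Let $\Phi\colon\Sigma\to\Aut(F)$ be the map given by Theorem \ref{thm-taut}, and choose $\varphi$ such that $Y=\Phi^{-1}(\varphi)$ is non-null. For $\gamma\in\G_1$, the images in $\Sigma/\G_2$ of the sets $(\gamma,1)Y$ all have the same positive measure. By equivariance, the images for $\gamma$ and $\gamma'$ are disjoint unless $\gamma^{-1}\gamma'\in\varphi^{-1}\G_2\varphi$. Since $\Sigma/\G_2$ has finite measure, $\G_1\cap\varphi^{-1}\G_2\varphi$ has finite index in $\G_1$. By symmetry, $\varphi\G_1\varphi^{-1}$ and $\G_2$ are commensurable.

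Finally, the groups $\mathcal A_N(c)$ are normal in $\Aut(F_N)$. If $u\in\gamma_{c+1}F_2\setminus\gamma_{c+2}F_2$, the automorphism \eqref{eq-rich} lies in $\mathcal A_N(c)$ and has no non-zero power in $\mathcal A_N(c+1)$. So distinct terms of the filtration are not commensurable, even up to conjugation.
\end{proof}

\end{document}
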